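\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\mth}{m^{\mathrm{th}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\md}[1]{\,(\mathrm{mod}\,#1)}

\begin{document}

\title{Curvatures in prime components of Apollonian circle packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

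\begin{abstract}
A prime component of an integral Apollonian packing is a maximal connected set of circles of odd prime curvature. We prove that every prime component contains almost all admissible primes as curvatures, and that the circles touching it contain almost all admissible integers. Almost all of these curvatures up to $X$ occur at least $(\log X)^{1/8}$ times. This answers the positive density questions and proves the growth conjecture of Friedlander, Fuchs, Harris, Hsu, Rickards, Sanden, Schindler and Stange.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cA$ be a primitive integral Apollonian circle packing. A positive integer is \emph{admissible} if it is congruent modulo $24$ to a curvature of $\cA$. A theorem of Bourgain and Kontorovich \cite{BK} asserts that
\[
\#\{n\leq X: n \text{ is admissible and is not a curvature of }\cA\}\ll X^{1-\delta}
\]
for some $\delta>0$. Earlier, Bourgain and Fuchs \cite{BF} had shown that a positive proportion of the integers are curvatures, and Bourgain \cite{Bo} had shown the same for the primes. Haag, Kertzer, Rickards and Stange \cite{HKRS} discovered that the exceptional set can be infinite.

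Call a circle \emph{prime} if its curvature is a positive odd prime. Sarnak \cite{Sa} observed that the prime circles of $\cA$ form infinite trees under tangency. Following Friedlander, Fuchs, Harris, Hsu, Rickards, Sanden, Schindler and Stange \cite{FFH}, a \emph{prime component} $\cP$ is a maximal tangency-connected set of prime circles. The \emph{thickened component} $\cP^{\mathrm{th}}$ consists of $\cP$ and all circles tangent to a circle of $\cP$. We write $m(n)$ and $\mth(n)$ for the numbers of circles of curvature $n$ in $\cP$ and in $\cP^{\mathrm{th}}$.

It is asked in \cite[\S1]{FFH} whether a positive proportion of the primes occur in $\cP$, and whether a positive proportion of the integers occur in $\cP^{\mathrm{th}}$. On the basis of computations, it is also conjectured in \cite[\S1.3]{FFH} that
\begin{equation}\label{growth}
\frac1{\pi(X)}\sum_{n\leq X}m(n)\to\infty,\qquad \frac1X\sum_{n\leq X}\mth(n)\to\infty .
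\end{equation}
Neither set of circles is an orbit of the Apollonian group, so the method of \cite{BK} does not apply. The best bounds known to us are
\[
\#\{n\leq X: m(n)>0\}\gg\frac{X}{(\log X)^{3/2}},\qquad
\#\{n\leq X: \mth(n)>0\}\gg\frac{X}{(\log\log X)^{1/2}}.
\]
The first follows from work of Fuchs, Hsu, Rickards, Schindler and Stange \cite{FHRSS}, which builds on Iwaniec \cite{Iw}. The second is proved in \cite{FFH}.

In this paper we show that both proportions are as large as the congruence conditions allow, and we prove \eqref{growth} with a power of $\log X$ to spare.

\begin{theorem}\label{main}
Let $\cP$ be any prime component of $\cA$, and let $X\geq 3$.
\begin{enumerate}
\item[(i)] We have $m(p)\geq(\log X)^{1/8}$ for all but $O(X(\log X)^{-17/16})$ admissible primes $p\leq X$.
\item[(ii)] We have $\mth(n)\geq(\log X)^{1/8}$ for all but $O(X(\log X)^{-1/16})$ admissible integers $n\leq X$.
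\end{enumerate}
\end{theorem}

The implied constants depend only on $\cP$. The following consequence is immediate.

\begin{cor}
Suppose that $k$ classes modulo $24$ are admissible, of which $k^*$ are invertible. Then, as $X\to\infty$,
\[
\#\{n\leq X:m(n)>0\}\sim\frac{k^*}{8}\pi(X),\qquad \#\{n\leq X:\mth(n)>0\}\sim\frac{k}{24}X .
\]
Moreover, both quotients in \eqref{growth} are $\gg(\log X)^{1/8}$.
\end{cor}

\subsection{Preliminaries}
By \cite[Proposition 2.1]{HKRS}, an integer is admissible exactly when its residues modulo $3$ and modulo $8$ lie in two sets determined by $\cA$. The possible sets are
\begin{equation}\label{adm}
\{0,1\},\ \{0,2\}\ \md 3\qquad\text{and}\qquad \{0,1,4\},\ \{0,4,5\},\ \{2,3,6,7\}\ \md 8 .
\end{equation}

A Gaussian integer is \emph{primitive} if no rational prime divides it. For an odd prime $a$, the group
\[
G_a=(\ZZ[i]/a\ZZ[i])^\times/(\ZZ/a\ZZ)^\times
\]
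is cyclic of order $a\pm1$. We write $[z]$ for the class of a Gaussian integer $z$ coprime to $a$. Note that $[\bar z]=[z]^{-1}$. Throughout, $a$ and $a'$ denote the curvatures of circles $C$ and $C'$. In Section \ref{sec2} we deduce the following lemma from Sarnak's description of the circles tangent to a given circle.

\begin{lemma}\label{param}
For each $C\in\cP$ there is a class $\gamma_C\in G_a$ such that, whenever $a\nmid n$, the number of circles of curvature $n$ tangent to $C$ is
\[
r_C(n)=\tfrac12\#\{z\in\ZZ[i]\text{ primitive}: |z|^2=n+a,\ [z]=\gamma_C\}.
\]
Each pair $(a,\gamma_C)$ arises from $O(1)$ circles of $\cP$. Each $C\in\cP$ is tangent to at most one prime circle of smaller curvature.
\end{lemma}

We put $r_C(n)=0$ if $a\mid n$. For a finite family $\cF\subset\cP$ with curvatures at most $X$, let
\[
R(n)=\sum_{C\in\cF}r_C(n).
\]
A disc touches at most six larger discs with disjoint interiors. Together with the last assertion of Lemma \ref{param}, this gives
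\begin{equation}\label{mR}
m(p)\geq R(p),\qquad \mth(n)\geq R(n)/6
\end{equation}
for all primes $p>X$ and all integers $n>X$.

We next describe the expected size of $R(n)$. Let $\chi$ be the non-trivial character modulo $4$. Take the normalised Haar measure on the primitive elements of $\ZZ_\ell[i]$, and let $\sigma_\ell$ be the density on $\ZZ_\ell$ of its image under the norm. Then $\sigma_2(n)=8/3$ if $n\equiv1\md4$ or $n\equiv2\md8$, and $\sigma_2(n)=0$ otherwise. For odd $\ell$, Hensel's lemma gives
\begin{equation}\label{sigma}
\sigma_\ell(n)=\frac{\ell}{\ell+\chi(\ell)}\big(1+\chi(\ell)\one_{\ell\mid n}\big)=1+\frac{\chi(\ell)c_\ell(n)}{\ell+\chi(\ell)},
\end{equation}
where $c_\ell$ is the Ramanujan sum. Given a parameter $y\geq5$, we set
\[
Q=4\prod_{\ell\leq y}\ell,\qquad \sigma(n)=\prod_{\ell\leq y}\sigma_\ell(n),\qquad M_C(n)=\frac{3\sigma(n+a)}{\pi a},\qquad M(n)=\sum_{C\in\cF}M_C(n).
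\]
These functions of $n$ have period $Q$.

Two quantities measure the dependence between the circles of $\cF$. For $h\neq0$, let $t(h)=\prod_{\ell\mid h}(1+\ell^{-1/2})$. For circles $C,C'$ of equal curvature $a$, let $B(C,C')$ be the set of primitive $\beta\in\ZZ[i]$, coprime to $a$, such that
\[
[\beta]^2=[u]\gamma_C\gamma_{C'}^{\pm1}
\]
for some unit $u$ and some choice of sign. We define
\[
\kappa(C)=\sum_{\substack{C'\in\cF\\a'=a}}\ \sum_{\substack{\beta\in B(C,C')\\|\beta|^2\leq a/10}}\frac1{\varphi(|\beta|^2)},\qquad
D=\sum_{C\in\cF}\frac{\kappa(C)}a,\qquad
E=\sum_{\substack{C,C'\in\cF\\a\neq a'}}\frac{t(a-a')}{aa'}.
\]

\subsection{General strategy}
Our main tool is a bound for the variance of $R(n)$, both over the integers and over the primes. We fix $\theta=10^{-4}$.

\begin{prop}\label{var}
Let $X$ and $y$ be sufficiently large, with $y\leq\sqrt{\log X}$. Suppose that the curvatures of $\cF\subset\cP$ lie in $[(\log X)^4,X^\theta]$, and that each curvature $a$ occurs at most $\sqrt a$ times. Then
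\begin{align}
\sum_{X<n\leq2X}\big(R(n)-M(n)\big)^2&\ll X\,(y^{-1/2}E+D),\label{varn}\\
\sum_{X<p\leq2X}\big(R(p)-M(p)\big)^2&\ll\frac{X\log y}{\log X}\,(y^{-1/2}E+D).\label{varp}
\end{align}
\end{prop}

We cannot evaluate $\sum_p r_C(p)r_{C'}(p)$. However, the summand in \eqref{varp} is non-negative, so the primes may be replaced by the integers without small prime factors before the square is expanded.

For $U\geq1$, we denote by $H(X,U)$ the statement
\[
\#\{p\in(X,2X]: p\text{ admissible},\ m(p)<U\}\leq U^{-1/2}\,X/\log X .
\]
Applying Proposition \ref{var} to the prime neighbours of a single circle, we obtain the following.

\begin{prop}\label{seed}
For each fixed $U\geq1$, the statement $H(X,U)$ holds for all sufficiently large $X$.
\end{prop}

This already shows that $\cP$ contains almost all admissible primes. The circles found in this way form a larger and more evenly distributed family, to which Proposition \ref{var} can be applied again. Theorem \ref{main} follows by induction on the scale.

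The use of a second moment over the neighbours of a fixed circle goes back to Bourgain and Fuchs \cite{BF}, and it is adapted to prime neighbours in \cite{FFH}. A second moment over binary forms indexed by primes was used by Diao \cite{Di} for the forms $x^2+py^2$; see also Green and Soundararajan \cite{GS}. As in \cite{Di}, we separate the diagonal and off-diagonal pairs of forms. In Lemma \ref{nbr} we also use an expansion in class group characters, in which only the real characters give a main term. The factorisation used for the diagonal pairs is similar to that of Blomer and Granville \cite{BG}.

\begin{remark}
It is further conjectured in \cite{FFH} that $\cP$ misses only finitely many of the prime curvatures of $\cA$, and that $\cP^{\mathrm{th}}$ misses only finitely many of all its curvatures. We do not prove this. Nor do we expect the exponent $1/8$ to be sharp. Heuristically, taking $\theta=1$ in Section \ref{sec5} suggests an exponent near $0.48$.
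\end{remark}

\begin{notation}
The letters $\ell$ and $p$ denote primes, and $\varepsilon$ is an arbitrarily small positive number. Implied constants may depend on $\cP$ and $\varepsilon$, but not on $y$ or $\cF$ unless we say so. Haar measures on $\ZZ_\ell$ and $\ZZ_\ell[i]$ have total mass one. A \emph{block} is an interval $(A,2A]$ with $A$ a power of two. We fix a smooth function $\omega\geq0$, supported on $[1/2,3]$ and equal to $1$ on $[1,2]$, and put $I=\int\omega$.
\end{notation}

\section{Circles tangent to a prime circle}\label{sec2}

\begin{proof}[Proof of Lemma \ref{param}]
Let $(a,b,c,d)$ be the curvatures of a Descartes configuration containing $C$. The form
\[
f(x_1,x_2)=(a+b)x_1^2+(a+b+d-c)x_1x_2+(a+d)x_2^2
\]
is primitive and positive definite, of discriminant $-4a^2$ \cite[Theorem 4.2]{GLMWY}. The circles tangent to $C$ correspond bijectively to the pairs $\pm v$ of primitive vectors in $\ZZ^2$. The circle attached to $v$ has curvature $f(v)-a$, and two such circles are tangent exactly when their vectors form a basis. See \cite{Sa} and \cite{St}.

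After a change of basis, $f=f_1x_1^2+2f_2x_1x_2+f_3x_2^2$ with $(f_1,2a)=1$. Since $f_1\mid f_2^2+a^2$, the ideal $(f_1,f_2+ai)$ has norm $f_1$. If $\lambda$ generates it, then
\[
f(x_1,x_2)=\big|\bar\lambda x_1+\lambda^{-1}(f_2+ai)x_2\big|^2 .
\]
Thus $f$ is the norm form on a lattice $\Lambda_C\subset\ZZ[i]$ of index $a$, and necessarily $\Lambda_C=\ZZ\bar\lambda+a\ZZ[i]$. Put $\gamma_C=[\bar\lambda]$. An element $z$ coprime to $a$ lies in $\Lambda_C$ if and only if $[z]=\gamma_C$. It is then primitive in $\Lambda_C$ if and only if it is primitive in $\ZZ[i]$. This proves the formula for $r_C(n)$.

If $(a,\gamma_C)=(a',\gamma_{C'})$, then $\Lambda_C=\Lambda_{C'}$. A basis $z_1,z_2$ of this lattice, together with $z_1-z_2$, gives Descartes configurations at $C$ and at $C'$ with the same curvatures. Hence an isometry of $\cA$ carries $C$ to $C'$, and it must preserve $\cP$. There are only finitely many such isometries. This is clear for bounded packings. The only unbounded case is the strip packing, in which $\cP$ lies in a bounded region cut out by the circles of curvature $0$ and $1$, and the isometry group is discrete.

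Finally, two prime neighbours of smaller curvature would give linearly independent primitive $z,z'\in\Lambda_C$ whose norms are even and less than $2a$. Both are congruent to $1+i$ modulo $2$. So $\operatorname{Im}(\bar zz')$ is a non-zero multiple of $2a$, which contradicts $|zz'|<2a$.
\end{proof}

A disc containing two independent vectors of a planar lattice contains a number of lattice points comparable to its area divided by the covolume. It follows that each class of $G_a$ contains $O(1+K/a)$ primitive elements of norm at most $K$. As $G_a$ is cyclic, $B(C,C')$ lies in at most eight classes, and so
\begin{equation}\label{Bcount}
\#\{\beta\in B(C,C'):|\beta|^2\leq K\}\ll1+K/a .
\end{equation}

\begin{lemma}\label{kappa}
Let $C\in\cF$.
\begin{enumerate}
\item[(i)] If $\cF$ has at most $U$ circles of curvature $a$, then $\kappa(C)\ll U^{1/4}$.
\item[(ii)] If all circles of $\cF$ are tangent to one prime circle of curvature $a_0<a$, then $\kappa(C)\ll t(a+a_0)$.
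\end{enumerate}
\end{lemma}

\begin{proof}
Given $C$ and $\beta$, there are at most four possibilities for $\gamma_{C'}$. By Lemma \ref{param}, each $\beta$ therefore occurs $O(1)$ times in the sum defining $\kappa(C)$. In case (i) this sum has $O(U)$ terms, by \eqref{Bcount}. Since $\varphi(k)\gg k^{3/4}$, we get $\kappa(C)\ll\sum_{j\ll U}j^{-3/4}\ll U^{1/4}$.

For (ii), recall that a primitive Gaussian integer is divisible by at most one Gaussian prime above each rational prime. Hence two primitive elements of the same norm can be written as
\begin{equation}\label{factor}
z=\alpha\beta,\qquad z'=u\alpha\bar\beta,
\end{equation}
with $\alpha,\beta$ primitive and $u$ a unit.

Fix a primitive $z_0$ of norm $a+a_0$ and class $\gamma_C$; it exists because $r_C(a_0)\geq1$. If $C'\in\cF$ has curvature $a$, there is likewise a primitive $z_0'$ of the same norm and of class $\gamma_{C'}$. Applying \eqref{factor} to $z_0,z_0'$, we see that each of $\gamma_C\gamma_{C'}^{\pm1}$ has the form $[u][\delta]^2$ with $\delta\mid z_0$.

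Now let $\beta\in B(C,C')$ with $|\beta|^2\leq a/10$. For one such $\delta$, the square of $\beta\bar\delta=s_1+is_2$ is real or purely imaginary modulo $a$. So $a$ divides one of $s_1$, $s_2$, $s_1\pm s_2$. One of these numbers must vanish, since
\[
|s_1|+|s_2|\leq\sqrt2\,|\beta||\delta|\leq\sqrt{2\cdot(a/10)\cdot2a}<a .
\]
Thus $\delta$ or $(1+i)\delta$ is a rational multiple of an associate of $\beta$. As $\beta$ is primitive, it divides $(1+i)z_0$. We conclude that
\[
\kappa(C)\ll\sum_{\beta\mid(1+i)z_0}\frac1{\varphi(|\beta|^2)}\ll\prod_{\ell\mid a+a_0}\Big(1+\frac{\ell}{(\ell-1)^2}\Big)\ll t(a+a_0).\qedhere
\]
\end{proof}

\begin{lemma}\label{regular}
Suppose that the curvatures of $\cF$ lie in a set of blocks $(A,2A]$, and let $\cL=\sum_A1/\log A$. Suppose also that
\begin{equation}\label{reg}
\#\{C\in\cF:A<a\leq2A,\ a\equiv c\md k\}\ll\frac{UA}{k^{3/4}\log A}
\end{equation}
for each of these blocks, each square-free $k\leq A^{1/100}$ and each $c$. Then, uniformly in $b\in\ZZ$,
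\[
\sum_{C\in\cF}\frac1a\ll U\cL,\qquad\sum_{C\in\cF,\ a>|b|}\frac{t(a-b)}a\ll U\cL,\qquad E\ll(U\cL)^2 .
\]
\end{lemma}

\begin{proof}
The first bound is the case $k=1$. If $|b|<a$ and $a\in(A,2A]$, the divisor bound gives
\[
t(a-b)=\sum_{k\mid a-b,\ k\leq A^{1/100}}\mu^2(k)k^{-1/2}+O(1).
\]
Summing with \eqref{reg} proves the second bound. The third follows on taking $b$ to be the smaller of $a$ and $a'$.
\end{proof}

We use the fundamental lemma of the sieve in the following form; see \cite[Theorem 18.11]{Ko}. Let $P$ be a product of distinct primes not exceeding $w$. Let $b_n\geq0$ satisfy $\sum_{d\mid n}b_n=g(d)Z+e_d$ for $d\mid P$, where $g$ is multiplicative and $0\leq g(\ell)\leq\min(1/2,3/\ell)$. Then for $s\geq1$,
\begin{equation}\label{FL}
\sum_{(n,P)=1}b_n=\big(1+O(e^{-s})\big)Z\prod_{\ell\mid P}(1-g(\ell))+O\Big(\sum_{d\mid P,\ d\leq w^s}|e_d|\Big).
\end{equation}

\begin{lemma}\label{sieve}
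Let $a,k,q$ be positive integers, and let $w\geq2$ and $q,w\leq T^{1/20}$. In any class of $\ZZ[i]$ modulo $q$, the number of $\alpha$ such that $|\alpha|^2\leq T$ and $k|\alpha|^2-a$ has no prime factor up to $w$ is
\[
\ll\frac{T}{q^2\log w}\cdot\frac{akq}{\varphi(akq)}.
\]
\end{lemma}

\begin{proof}
Apply \eqref{FL} with $s=1$ to the primes $\ell\leq w$ not dividing $2akq$. Here $Z=\pi T/q^2$, $g(\ell)=(\ell-\chi(\ell))/\ell^2$ and $e_d\ll d^2T^{1/2}$.
\end{proof}

\section{Proof of Proposition \ref{var}}

For $\ell\neq a$, put $\sigma_{C,\ell}(n)=\sigma_\ell(n+a)$. The norms of the elements of class $\gamma_C$ fill one coset of the squares in $(\ZZ/a\ZZ)^\times$. Put $\sigma_{C,a}(n)=2a^2/(a^2-1)$ if $n$ lies in this coset, and $\sigma_{C,a}(n)=0$ otherwise.

\begin{lemma}\label{corr}
Let $C,C'\in\cP$ with $a\neq a'$, and suppose that $aa'q\leq X^{1/4}$. For any integer $c$,
\begin{align*}
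\sum_{n\equiv c\md q}\omega\Big(\frac nX\Big)r_C(n)&=\frac{3IX}{\pi a}\prod_\ell\int_{c+q\ZZ_\ell}\sigma_{C,\ell}+O\big((aq)^8X^{199/200}\big),\\
\sum_{n\equiv c\md q}\omega\Big(\frac nX\Big)r_C(n)r_{C'}(n)&=\frac{9IX}{\pi^2aa'}\prod_\ell\int_{c+q\ZZ_\ell}\sigma_{C,\ell}\,\sigma_{C',\ell}+O\big((aa'q)^8X^{199/200}\big).
\end{align*}
\end{lemma}

\begin{proof}
We prove the second formula. Let $h=a-a'$. The sum is one quarter of a weighted count of the primitive $z,z'$ with
\[
|z|^2-|z'|^2=h,\qquad[z]=\gamma_C,\qquad[z']=\gamma_{C'},\qquad|z|^2-a\equiv c\md q .
\]
We may replace the weight by $\omega((|z|^2+|z'|^2)/2X)$ at a cost of $O(aa'X^\varepsilon)$.

We detect primitivity by the sums $\sum_{e\mid z}\mu(e)\sum_{e'\mid z'}\mu(e')$. Let $K=X^{1/100}$. By the divisor bound, the terms with $\max(e,e')>K$ contribute $O(X^{1+\varepsilon}/K)$. For $e,e'\leq K$, the remaining congruences define a set $\cB_{e,e'}$ of period $aa'qee'$. Lemma \ref{det} in the appendix, with $N=X^{1/2}$, evaluates the corresponding count as
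\[
\pi^2IX\,\fS(\cB_{e,e'},h)+O\big((aa'qee')^7|h|X^{3/4+\varepsilon}\big).
\]
The sum of these errors is $O((aa'q)^8X^{0.92})$.

By the Chinese remainder theorem,
\[
\fS(\cB_{e,e'},h)=\prod_\ell\int_{c+q\ZZ_\ell}\nu_{\ell,e}\,\nu'_{\ell,e'}.
\]
Here $\nu_{\ell,e}$ is the density of the image under $z\mapsto|z|^2-a$ of Haar measure on $e\ZZ_\ell[i]$, further restricted to $[z]=\gamma_C$ if $\ell=a$. The function $\nu'_{\ell,e'}$ is defined in the same way from $C'$.

To bound this product, drop the conditions modulo $aa'q$. For $\ell\nmid2h$, the factor is then $1-\ell^{-2}$ if $\ell\nmid ee'$, at most $2\ell^{-2}$ if $\ell$ divides exactly one of $e,e'$, and zero if it divides both. For $\ell\mid2h$ it is $O(1)$, because the density of the norm at $n$ is $O(1+v_\ell(n))$. For square-free $e,e'$ we obtain
\[
\fS(\cB_{e,e'},h)\ll|h|^5\tau(e)\tau(e')(ee')^{-2}.
\]
We may therefore complete the sums over $e$ and $e'$, at a cost of $O(|h|^5X^{1+\varepsilon}/K)$.

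Finally, $\nu_{\ell,1}-\nu_{\ell,\ell}$ equals $(1-\ell^{-2})\sigma_{C,\ell}$ for $\ell\neq a$, and $a^{-1}(1-a^{-2})\sigma_{C,a}$ for $\ell=a$. The completed sum thus gives the stated Euler product, with the constant $\frac14\pi^2(6/\pi^2)^2/aa'=9/(\pi^2aa')$.

The first formula is proved in the same way. In place of Lemma \ref{det}, one uses the fact that a class modulo $q_1$ contributes $\pi IXq_1^{-2}+O(X^{1/2})$ to $\sum_z\omega((|z|^2-a)/X)$.
\end{proof}

We prove \eqref{varn} and \eqref{varp} together. For \eqref{varn}, let $\cN=\ZZ$, $V=1$ and $P=1$. For \eqref{varp}, put $w=X^{\theta/\log y}$, let $\cN$ be the set of integers with no prime factor up to $w$, and let
\[
V=\prod_{\ell\leq w}(1-\ell^{-1})\asymp\frac{\log y}{\log X},\qquad P=\prod_{y<\ell\leq w}\ell .
\]
Note that $Q\leq X^\theta$, that $y<w$, and that all curvatures of $\cF$ exceed $y$. Write $\Delta_C=r_C-M_C$ and $\langle F,F'\rangle=\sum_{n\in\cN}\omega(n/X)F(n)F'(n)$. By positivity, it is enough to show that
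\begin{equation}\label{goal}
\sum_{C,C'\in\cF}\langle\Delta_C,\Delta_{C'}\rangle\ll XV(y^{-1/2}E+D).
\end{equation}

\subsection{The off-diagonal part}
Suppose that $h=a-a'\neq0$. Fix a class $c$ modulo $Q$, which is taken to be invertible in the case of \eqref{varp}. Let $F\in\{r_C,M_C\}$ and $F'\in\{r_{C'},M_{C'}\}$. For $\ell>y$, put $F_\ell=\sigma_{C,\ell}$ if $F=r_C$, and $F_\ell=1$ if $F=M_C$. Define $F'_\ell$ similarly, and set
\[
\alpha_\ell=\int_{\ZZ_\ell}F_\ell F'_\ell,\qquad\beta_\ell=\int_{\ell\ZZ_\ell}F_\ell F'_\ell .
\]
For $d\mid P$ with $d\leq X^\theta$, Lemma \ref{corr} and the periodicity of $M_C$ and $M_{C'}$ give
\[
\sum_{\substack{n\equiv c\md Q\\d\mid n}}\omega\Big(\frac nX\Big)F(n)F'(n)=\frac{IX}QM_C(c)M_{C'}(c)\prod_{\ell>y}\alpha_\ell\prod_{\ell\mid d}\frac{\beta_\ell}{\alpha_\ell}+O\big(X^{199/200+32\theta}\big).
\]

By \eqref{sigma}, for odd $\ell$ we have
\begin{equation}\label{local}
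\int_{\ZZ_\ell}\sigma_\ell(n+a)\sigma_\ell(n+a')\,dn=1+\frac{c_\ell(h)}{(\ell+\chi(\ell))^2}=1+\frac{\one_{\ell\mid h}}\ell+O(\ell^{-2}).
\end{equation}
So for $\ell\nmid aa'$, the number $\alpha_\ell$ is given by \eqref{local} if $(F,F')=(r_C,r_{C'})$, and equals $1$ otherwise. In every case $\beta_\ell=\ell^{-1}+O(\ell^{-2})$ for these $\ell$. For $\ell\in\{a,a'\}$ we have $\alpha_\ell=1+O(\ell^{-1})$ and $0\leq\beta_\ell\leq2/\ell$.

We apply \eqref{FL} with $s=\log y$. With $V_P=\prod_{\ell\mid P}(1-\ell^{-1})$, this gives
\[
\sum_{\substack{n\equiv c\md Q\\(n,P)=1}}\omega\Big(\frac nX\Big)F(n)F'(n)=\frac{IXV_P}QM_C(c)M_{C'}(c)\,\Pi\,\big(1+O(y^{-1})\big)+O\big(X^{199/200+33\theta}\big).
\]
Here $\Pi=\Pi_h:=\prod_{\ell\mid h,\,\ell>y}(1+\ell^{-1})$ if $(F,F')=(r_C,r_{C'})$, and $\Pi=1$ in the other three cases. When we combine the four cases to form $\Delta_C\Delta_{C'}$, the factor $\Pi(1+O(y^{-1}))$ is replaced by $O(\Pi_h-1+\Pi_h/y)$.

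We now sum over $c$. By \eqref{local},
\[
\frac{V_P}Q\sum_c\sigma(c+a)\sigma(c+a')\ll V\prod_{\ell\mid h,\ \ell\leq y}(1+\ell^{-1}).
\]
For \eqref{varp} we have used that omitting $c\equiv0\md\ell$ lowers the factor at $\ell$ by $\ell^{-1}+O(\ell^{-2})$. Moreover,
\[
\Big(\Pi_h-1+\frac{\Pi_h}y\Big)\prod_{\ell\mid h,\ \ell\leq y}(1+\ell^{-1})\leq\sum_{k\mid h,\ k>y}\frac{\mu^2(k)}k+\frac{t(h)}y\ll y^{-1/2}t(h).
\]
The total remainder is $O(X^{199/200+34\theta})$, which is $O(X^{1-3\theta})$ and can be absorbed. Hence
\[
\langle\Delta_C,\Delta_{C'}\rangle\ll XVy^{-1/2}\,\frac{t(a-a')}{aa'},
\]
and the off-diagonal part of \eqref{goal} is $O(XVy^{-1/2}E)$.

\subsection{The diagonal part}
All the functions $r_C$ and $M_C$ are non-negative. So for $a=a'$ we have $\langle\Delta_C,\Delta_{C'}\rangle\leq\langle r_C,r_{C'}\rangle+\langle M_C,M_{C'}\rangle$. By \eqref{local} with $h=0$,
\[
\langle M_C,M_{C'}\rangle\ll Xa^{-2}\log y\ll XVa^{-2}(\log X)^2 .
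\]

For $\langle r_C,r_{C'}\rangle$, we count primitive $z,z'$ of classes $\gamma_C,\gamma_{C'}$ with $|z|^2=|z'|^2\leq4X$ and $|z|^2-a\in\cN$. We factorise them as in \eqref{factor}. After replacing $z'$ by its conjugate and interchanging $\alpha$ and $\beta$ if necessary, we may assume that $|\beta|\leq|\alpha|$. Then $k=|\beta|^2\leq2X^{1/2}$. Since $\gamma_{C'}^{\pm1}=[u]\gamma_C[\beta]^{-2}$, we have $\beta\in B(C,C')$.

Given $\beta$, the element $\alpha$ has class $\gamma_C[\beta]^{-1}$, so it lies in one of $a-1$ classes modulo $a$. It also satisfies $|\alpha|^2\leq4X/k$ and $k|\alpha|^2-a\in\cN$. The number of such $\alpha$ is $O(XV/(a\varphi(k)))$. This follows from Lemma \ref{sieve} in the case of \eqref{varp}, and is trivial in the case of \eqref{varn}. By \eqref{Bcount} and a dyadic decomposition, the terms with $k>a/10$ contribute $O((\log X)^2/a)$ to $\sum_\beta1/\varphi(k)$. Therefore
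\[
\langle\Delta_C,\Delta_{C'}\rangle\ll\frac{XV}a\Big(\sum_{\substack{\beta\in B(C,C')\\|\beta|^2\leq a/10}}\frac1{\varphi(|\beta|^2)}+\frac{(\log X)^2}a\Big),
\]
where only an upper bound is asserted and needed.

For each $C$ there are at most $\sqrt a\leq a/(\log X)^2$ circles $C'$. Also $\kappa(C)\geq1$, because $1\in B(C,C)$. The diagonal part of \eqref{goal} is therefore at most $O(XVD)$. This completes the proof of Proposition \ref{var}.

\section{Proof of Proposition \ref{seed}}

We need to count the prime neighbours of a fixed circle with multiplicity. This is a variant of the problem of a prime and two squares, solved by Hooley \cite{Ho} and Linnik \cite{Li}. We deduce it from two published results.

The first is a special case of a theorem of Assing, Blomer and Li \cite[Theorem 2.1]{ABL}, combined with the prime number theorem. Fix $Q$, a positive $a\mid Q$, and integers $c,c_0$ coprime to $Q$. For any $A>0$, uniformly for $K\leq Y^{1/2}$,
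\begin{equation}\label{ABL}
\sum_{\substack{d\leq K\\d\equiv c_0\md Q}}\Big(\sum_{\substack{p\leq Y,\ d\mid p+a\\p\equiv c\md Q}}\log p-\frac Y{\varphi(dQ)}\Big)\ll_{A,Q}\frac Y{(\log Y)^A}.
\end{equation}
The second is a special case of a theorem of Nair and Tenenbaum \cite[Theorem 3]{NT}. If $f$ is multiplicative and $0\leq f\leq\tau$, then for fixed $a\geq1$,
\begin{equation}\label{NT}
\sum_{Y<p\leq2Y}f(p+a)\ll_a\frac Y{(\log Y)^2}\exp\Big(\sum_{\ell\leq Y}\frac{f(\ell)}\ell\Big).
\end{equation}

\begin{lemma}\label{nbr}
Let $C\in\cP$, and let $y\geq a$ be sufficiently large. Suppose that
\begin{equation}\label{cond}
(c,Q)=1,\qquad c+a\equiv2\md8,\qquad(c+a,Q)=2,\qquad\sigma_{C,a}(c)\neq0 .
\end{equation}
If $Y$ is sufficiently large in terms of $y$, then
\[
\sum_{\substack{Y<p\leq2Y\\p\equiv c\md Q}}r_C(p)\gg_C\frac Y{\varphi(Q)\log Y}.
\]
\end{lemma}

\begin{proof}
For a character $\psi$ of $G_a$ with $\psi([i])=1$, let
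\[
\lambda_\psi(n)=\frac14\sum_{z\text{ primitive},\ |z|^2=n}\psi([z])\quad\text{if }a\nmid n,
\]
and let $\lambda_\psi(n)=0$ otherwise. This function is multiplicative, and $|\lambda_\psi|\leq\tau$. The characters with $\psi([i])\neq1$ cancel on summing over associates. So orthogonality gives
\[
r_C(p)=\frac2{|G_a|}\sum_{\psi([i])=1}\bar\psi(\gamma_C)\lambda_\psi(p+a).
\]
The real characters of $G_a$ are $1$ and $[z]\mapsto(|z|^2/a)$, the Legendre symbol. Since $\sigma_{C,a}(c)\neq0$, each of them contributes $\lambda_1(p+a)$ to the sum.

Suppose that $\psi$ is not real. Then $\lambda_\psi(\ell)=0$ for $\ell\equiv3\md4$, and $\lambda_\psi(\ell)=2\operatorname{Re}\psi([\varpi])$ for split primes $\ell=\varpi\bar\varpi\neq a$. The prime ideals of $\ZZ[i]$ are equidistributed in the ray classes modulo $a$. Hence
\[
\sum_{\ell\leq Y}\frac{|\lambda_\psi(\ell)|}\ell\sim\Big(\frac1{|G_a|}\sum_{\gamma\in G_a}|\operatorname{Re}\psi(\gamma)|\Big)\log\log Y,
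\]
and the constant in brackets is less than $1$. By \eqref{NT}, such characters contribute $o(Y/\log Y)$.

It remains to bound $\sum_p\lambda_1(p+a)$ from below. Write $n=(p+a)/2$, so that $n\equiv1\md4$ and $(n,Q)=1$. Let $\rho=1*\chi$. On discarding the imprimitive elements of norm $n$, we find that
\begin{equation}\label{imprim}
\lambda_1(p+a)=\lambda_1(n)\geq\rho(n)-\sum_{\ell>y,\ \ell^2\mid n}\rho(n/\ell^2).
\end{equation}

We have $\rho(n)=2\sum_{d\mid n,\ d\leq\sqrt n}\chi(d)$, apart from an error $O(1)$ when $n$ is a square. Divide $(Y,2Y]$ into $\lceil(\log Y)^3\rceil$ intervals of equal length. On each interval $(Y_1,Y_2]$, replace the condition $d\leq\sqrt n$ by $d\leq\sqrt{Y_1/2}$. Ignoring the primality of $p$, we see that this changes the sum over $p$ by $O(Y(\log Y)^{-3})$ in total. We then apply \eqref{ABL} at both ends of each interval, for each class $c_0$. This yields
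\[
\sum_{\substack{Y<p\leq2Y\\p\equiv c\md Q}}\rho\Big(\frac{p+a}2\Big)\sim\frac{2Y}{\varphi(Q)\log Y}\sum_{(d,Q)=1}\frac{\chi(d)}{\varphi(d)}\qquad(Y\to\infty).
\]
The last series equals $\prod_{\ell>y}(1+\chi(\ell)/\ell+O(\ell^{-2}))$, which tends to $1$ as $y\to\infty$.

The contribution of a prime $\ell$ to the subtracted term in \eqref{imprim} is at most the number of $\alpha\in\ZZ[i]$ for which $\ell^2|\alpha|^2-a$ is a prime in $(Y,2Y]$ congruent to $c$. These $\alpha$ lie in $O(Q)$ classes modulo $Q$, since $\prod_{p\leq y}(1-\chi(p)/p)\ll1$. For $\ell\leq Y^{1/4}$, Lemma \ref{sieve} bounds their number by $O(Y/(\ell^2\varphi(Q)\log Y))$. For larger $\ell$ we use the trivial bound $O(Y/\ell^2)$. The subtracted term thus contributes
\[
\ll\frac Y{y\varphi(Q)\log Y}+Y^{3/4},
\]
which is acceptable when $y$ and then $Y$ are large.
\end{proof}

Classes $c$ satisfying \eqref{cond} always exist. So every circle of $\cP$ has prime neighbours of arbitrarily large curvature congruent to $2-a$ modulo $8$. Apply this twice and compare with \eqref{adm}. We see that for each invertible admissible class $b$ modulo $24$, there is a circle $C_0\in\cP$ of curvature $a_0>5$ with $a_0\equiv b\md{24}$. Fix $b$ and $C_0$. It suffices to treat the primes $p\equiv b\md{24}$.

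Let $y$ be large, and let $X$ be large in terms of $y$. We take $\cF$ to be the set of prime circles tangent to $C_0$ whose curvatures lie in the blocks $(A,2A]$ with
\[
\exp(\sqrt{\log X})\leq A\leq X^\theta/2 .
\]
Then $\cF\subset\cP$ and $\cL\asymp\log\log X$. Each curvature $a$ occurs $r_{C_0}(a)\leq2\tau(a+a_0)\leq\sqrt a$ times.

For square-free $k$, a congruence $|z|^2-a_0\equiv c\md k$ has at most $k\tau(k)$ solutions $z$ modulo $k$. Hence Lemma \ref{sieve} gives \eqref{reg} with $U=1$. By Lemma \ref{regular} and Lemma \ref{kappa}(ii),
\[
E\ll\cL^2,\qquad D\ll\cL .
\]

Next let $p\in(X,2X]$ with $p\equiv b\md{24}$. Consider the classes $c$ modulo $Q$ that satisfy \eqref{cond} for $C_0$ and have $p+c$ coprime to the odd part of $Q$. We may take $c\equiv2-b\md8$ and $c\equiv b\md3$. There is at least one choice modulo $a_0$, and there are at least $\ell-3$ choices modulo every other prime $5\leq\ell\leq y$. So there are $\gg\varphi(Q)/(\log y)^2$ such classes. Each has $p+c\equiv2\md8$, and hence $\sigma(p+c)\gg1$. Lemma \ref{nbr} now gives
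\[
M(p)\gg\cL/(\log y)^2 .
\]

If $m(p)<U$ and $X$ is large, then $R(p)<U\leq M(p)/2$ by \eqref{mR}. By \eqref{varp}, the number of such $p$ is
\[
\ll\frac X{\log X}(\log y)^5\big(y^{-1/2}+\cL^{-1}\big).
\]
Choosing first $y$ and then $X$ large in terms of $U$, we obtain Proposition \ref{seed}.

\section{Proof of Theorem \ref{main}}\label{sec5}

Let $\eta=0.13$ and $L=10^{16}$. We choose $U_0$ large in terms of $\cP$, and then $X_0$ large in terms of $U_0$. Define
\[
U(X)=U_0\Big(\frac{\log X}{\log X_0}\Big)^\eta .
\]
We will prove by induction that $H(X,U(X))$ holds for all $X\geq X_0$.

By Proposition \ref{seed}, we may assume that $H(X,U_0(L/\theta)^\eta)$ holds for all $X\geq X_0$. Since $H(X,U)$ becomes stronger as $U$ increases, this covers the range $X_0\leq X\leq X_0^{L/\theta}$. Now let $X>X_0^{L/\theta}$, and suppose that $H(A,U(A))$ holds for $X_0\leq A\leq X^\theta$. We write $U=U(X)$ and take $y=U^2$. Then $y\leq\sqrt{\log X}$ if $X_0$ is large.

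Consider the blocks $(A,2A]$ with $X^{\theta/L}\leq A\leq X^\theta/2$. For these we have $U(A)\asymp U$ and $\cL\asymp1$. Call an admissible prime $a\in(A,2A]$ \emph{good} if $m(a)\geq U(A)$, and \emph{bad} otherwise. We form $\cF$ by choosing $\lceil U(A)\rceil$ circles of $\cP$ with curvature $a$, for each good $a$ in each block.

The Brun--Titchmarsh inequality gives \eqref{reg}. By Lemma \ref{regular} and Lemma \ref{kappa}(i), we have $E\ll U^2$ and $D\ll U^{5/4}$. Proposition \ref{var} therefore yields
\begin{equation}\label{final}
\sum_{X<n\leq2X}\big(R(n)-M(n)\big)^2\ll XU^{5/4},\qquad
\sum_{X<p\leq2X}\big(R(p)-M(p)\big)^2\ll\frac{XU^{5/4}\log U}{\log X}.
\end{equation}

It remains to bound $M(n)$ from below for admissible $n$. Inspection of \eqref{adm} shows that there is an invertible admissible class $b$ modulo $24$ with
\[
\sigma_2(n+b)\sigma_3(n+b)=\tfrac83\cdot\tfrac32=4 .
\]
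Let $Q'=\prod_{5\leq\ell\leq y}\ell$. For $a\equiv b\md{24}$, formula \eqref{sigma} gives
\[
\sigma(n+a)=4\prod_{\ell\mid Q'}\frac\ell{\ell+\chi(\ell)}\sum_{d\mid(n+a,\,Q')}\chi(d).
\]
The product here is $\asymp1$. If $a$ is a prime in one of our blocks, only divisors $d$ coprime to $n$ occur. Since $24Q'\leq A^{1/3}$, the Bombieri--Vinogradov theorem and partial summation give
\begin{equation}\label{BV}
\sum_{\substack{A<a\leq2A,\ a\text{ prime}\\a\equiv b\md{24}}}\frac{\sigma(n+a)}a=\frac{\varrho(n)}2\int_A^{2A}\frac{dx}{x\log x}+O\big((\log A)^{-3}\big)
\end{equation}
uniformly in $n$, where
\[
\varrho(n)=\prod_{\ell\mid Q'}\frac\ell{\ell+\chi(\ell)}\prod_{\ell\mid Q',\ \ell\nmid n}\Big(1+\frac{\chi(\ell)}{\ell-1}\Big).
\]
We always have $\varrho(n)\gg1/\log y$. If $(n,Q')=1$, the factor at $\ell$ is $\ell^2/(\ell^2-1)$ when $\chi(\ell)=1$, and $1-(\ell-1)^{-2}$ when $\chi(\ell)=-1$. In this case
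\[
\varrho(n)\geq\frac{25}{24}\Big(1-\sum_{j\geq1}\frac1{(4j+2)^2}\Big)>0.98,\qquad\text{so that}\qquad\frac{3\varrho(n)}{2\pi}>0.467 .
\]

We must remove the bad primes from \eqref{BV}. Since $\sigma(n+a)^2\ll\sum_{d\mid(n+a,Q')}\tau_3(d)$, the Brun--Titchmarsh inequality gives
\[
\sum_{A<a\leq2A,\ a\text{ prime}}\sigma(n+a)^2\ll\frac{A(\log y)^3}{\log A}.
\]
By the Cauchy--Schwarz inequality and $H(A,U(A))$, the bad primes contribute $O(U^{-1/4}(\log U)^{3/2}/\log A)$ to \eqref{BV}. When $U_0$ is large, this is an arbitrarily small fraction of the main term.

We now multiply \eqref{BV} by $3U(A)/\pi$ and sum over the blocks. For all admissible $n$ we obtain
\begin{equation}\label{Mn}
M(n)\gg U/\log U .
\end{equation}
For admissible primes $p>X$ we obtain, more precisely,
\[
M(p)\geq0.46\int_{X^{\theta/L}}^{X^\theta}\frac{U(x)\,dx}{x\log x}=0.46\,\frac{\theta^\eta(1-L^{-\eta})}\eta\,U>1.05\,U,
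\]
since $\theta^\eta>0.3$ and $L^{-\eta}<0.01$.

If $m(p)<U$, then \eqref{mR} gives $M(p)-R(p)>U/20$. By \eqref{final}, this happens for $O(U^{-3/4}(\log U)X/\log X)$ admissible primes in $(X,2X]$. For large $U_0$ that is at most $U^{-1/2}X/\log X$. Thus $H(X,U)$ holds, and the induction is complete.

Similarly, \eqref{mR}, \eqref{final} and \eqref{Mn} show that $\mth(n)\gg U/\log U$ for all but $O(XU^{-3/4}(\log U)^2)$ admissible $n\in(X,2X]$.

Finally, $U(X)\asymp(\log X)^\eta$ with $\eta>1/8$. Summing over dyadic intervals between $X^{1/2}$ and $X$, we obtain both parts of Theorem \ref{main}.

\appendix

\section{Differences of two norms in residue classes}

Let $F(z,z')=|z|^2-|z'|^2$, and let $\cB\subset\ZZ[i]^2$ be a union of classes modulo $q$. For a smooth function $\Phi$ with compact support in $\mathbb{C}^2\setminus\{0\}$, and for $h\neq0$, define
\[
J(\Phi)=\lim_{\delta\to0}\frac1{2\delta}\int_{|F|<\delta}\Phi,\qquad
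\fS(\cB,h)=\lim_{j\to\infty}j!\cdot\operatorname{dens}\{x\in\cB:F(x)\equiv h\md{j!}\}.
\]
Here $\operatorname{dens}$ is the density of a periodic set. For $\Phi=\omega((|z|^2+|z'|^2)/2)$ we have $J(\Phi)=\pi^2I$.

The method of the next lemma is classical and goes back to Estermann \cite{Es}. We give the proof because we need the uniformity in $q$ and $h$.

\begin{lemma}\label{det}
The limit $\fS(\cB,h)$ exists, and for $0<|h|\leq N$ we have
\[
\sum_{x\in\cB,\ F(x)=h}\Phi(x/N)=J(\Phi)\,\fS(\cB,h)N^2+O_{\Phi,\varepsilon}\big(q^7|h|N^{3/2+\varepsilon}\big).
\]
\end{lemma}

\begin{proof}
In the coordinates $x_1,x_2=\operatorname{Re}z\pm\operatorname{Re}z'$ and $x_3,x_4=\operatorname{Im}z'\pm\operatorname{Im}z$, we have $F=x_1x_2-x_3x_4$. The set $\cB$ becomes a union of classes of $\ZZ^4$ modulo $2q$. The change of variables multiplies $J$ by $4$ and divides $\fS$ by $4$. So it is enough to treat this form on a single class $x\equiv\xi\md q$ of $\ZZ^4$, with error $O(q^3|h|N^{3/2+\varepsilon})$. By a partition of unity and the symmetries of $F$, we may assume that $x_1$ is positive and bounded away from zero on the support of $\Phi$.

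Fix $x_1=n\asymp N$ with $n\equiv\xi_1\md q$, and put $r=nq$ and $b=n\xi_2-h$. The solutions correspond to the pairs $(u,v)=(x_3,x_4)$ with
\begin{equation}\label{uv}
u\equiv\xi_3,\quad v\equiv\xi_4\md q,\qquad uv\equiv b\md r .
\end{equation}
Their weight is $\Psi_{n/N}(u/N,v/N)$, where
\[
\Psi_\lambda(u,v)=\Phi\big(\lambda,(uv+hN^{-2})/\lambda,u,v\big).
\]
The support and the derivatives of this function are bounded in terms of $\Phi$. By Poisson summation, the sum over $u,v$ equals
\begin{equation}\label{poisson}
\frac{N^2}{r^2}\sum_{k,l\in\ZZ}S(k,l)\,\widehat\Psi_{n/N}\Big(\frac{kN}r,\frac{lN}r\Big).
\end{equation}
Here $S(k,l)$ is the sum of $e((ku+lv)/r)$ over the solutions of \eqref{uv} modulo $r$.

We first treat $(k,l)\neq(0,0)$. Let $T(k,l)$ be the same sum without the conditions modulo $q$. Sorting its terms by $d=(u,r)$, we find that
\[
T(k,l)=\sum_{d\mid(b,l,r)}d\,\mathrm{Kl}(k,lb/d^2;r/d),
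\]
where $\mathrm{Kl}$ is the Kloosterman sum. Weil's bound gives $|T(k,l)|\leq\tau(r)^2r^{1/2}(b,r)(k,l,r)^{1/2}$.

On detecting the conditions modulo $q$ by additive characters, we get
\[
|S(k,l)|\leq\max_{j_1,j_2}|T(k+j_1n,l+j_2n)|.
\]
Now $(b,r)\leq q|h|$ and $(k+j_1n,l+j_2n,r)\leq q(|k|+|l|)$. Hence
\[
S(k,l)\ll(qN)^{1/2+\varepsilon}q^{3/2}|h|(|k|+|l|)^{1/2}.
\]
The Fourier transform in \eqref{poisson} is $O((1+(|k|+|l|)/q)^{-3})$, and $N/r\ll1/q$. So the non-zero frequencies contribute $O(q^3|h|N^{1/2+\varepsilon})$ for each $n$, which is acceptable.

We turn to the zero frequency. For $s\geq1$, let $g_s(n)$ be the mean value over $(x_2,x_3,x_4)\in\ZZ^3$ of
\[
\one_{x\equiv\xi\md q}\,c_s(F(x)-h),\qquad x=(n,x_2,x_3,x_4).
\]
This function of $n$ has period $qs$. The mean over $x_2$ vanishes unless $s\mid qn$, and then the mean over $x_4$ vanishes unless $s\mid qx_3$. When both conditions hold, $q(F(x)-h)\equiv-qh\md s$, so that $|c_s(F(x)-h)|\leq q|h|$. The conditions on $x_2$ and $x_4$ have density $q^{-2}$, and the condition $s\mid qx_3$ has density at most $q/s$. It follows that
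\begin{equation}\label{gs}
|g_s(n)|\leq\frac{|h|}s\,\one_{s\mid qn}.
\end{equation}
In particular, the mean value $\bar g_s$ of $g_s$ satisfies $|\bar g_s|\leq q|h|/s^2$.

Since $\sum_{s\mid K}c_s(j)=K\one_{K\mid j}$, the limit defining $\fS$ exists, and
\[
\fS=\sum_{s\geq1}\bar g_s\ll q|h| .
\]
The same identity with $K=r$ shows that $\sum_sg_s(n)=S(0,0)/(qr)$ for $n\equiv\xi_1\md q$. For other $n$, all $g_s(n)$ vanish. Put $W(\lambda)=\lambda^{-1}\widehat\Psi_\lambda(0,0)$. The zero frequencies then contribute
\[
N\sum_{s\geq1}\sum_ng_s(n)W(n/N).
\]

For $s\leq N^{1/2}$, we split the inner sum into classes modulo $qs$. By \eqref{gs} it equals $N\bar g_s\int W+O(q|h|)$. For $s>N^{1/2}$, the same bound shows that it is $O(Nq|h|/s^2)$. The total is therefore
\[
N^2\fS\int W+O(q|h|N^{3/2}).
\]
As $\int W=J(\Phi)+O(|h|N^{-2})$, the lemma follows.
\end{proof}

\end{document}
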